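\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\dH}{\dim_{\rm H}}

\title{Interior of distance sets and of sums of sets and spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mattila and Sj\"olin proved that the distance set of a compact set in $\R^d$ has non-empty interior if the set has dimension greater than $\frac{d+1}2$. Falconer's examples show that dimension $\frac d2$ is necessary. We close this gap up to a negative power of $d$: for all large $d$, dimension greater than
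$\frac d2+\frac{(\log d)^3}{\sqrt d}$
is enough. Above this threshold the distance measure of every Frostman measure has a continuous density, spherical averages are bounded on $L^2$ of the measure, and $A+B+S^{d-1}$ has non-empty interior. The main step is an almost orthogonality estimate for Schr\"odinger propagators between fractal sets.
\end{abstract}

\maketitle

\section{Introduction}

For compact sets $A,B\subset\R^d$, a number $t\ge0$ belongs to the distance set
\[
\Delta(A,B)=\{|x-y|:x\in A,\ y\in B\}
\]
exactly when $B$ meets $A+tS^{d-1}$. We ask how large $A$ and $B$ must be for this to happen for a whole interval of $t$, and for $A+B+S^{d-1}$ to have an interior point.

Simon and Taylor \cite{ST} studied such questions in the plane. They showed that even a set $A$ of full measure can have $(A+S^1)^\circ=\emptyset$. They found interior points, in sums with curves and in distance sets, for products of sufficiently thick Cantor sets. The range of four-corner Cantor sets which they left open was settled in \cite{LSW}. When two sets are involved, a bound on the dimension is enough, with no structural assumption.

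\begin{theorem}[Mattila, Sj\"olin \cite{MS}]
If $A\subset\R^d$ is compact and $\dH A>\frac{d+1}2$, then $\Delta(A,A)^\circ\ne\emptyset$.
\end{theorem}

This was extended to other curved norms by Iosevich, Mourgoglou and Taylor \cite{IMT}, and to chains by Bennett, Iosevich and Taylor \cite{BIT}. Falconer \cite{F} showed that $\Delta(A,A)$ can have measure zero when $\dH A<\frac d2$. His conjecture that it has positive measure when $\dH A>\frac d2$ was recently proved by OpenAI \cite{OAI}; see also \cite{BIY,ILLLR}. Those arguments average over the distance and do not produce intervals. For the interior, the exponent $\frac{d+1}2$ has been lowered for Cartesian products \cite{KPS}, but for general sets it remains the best in the literature in every dimension; see \cite{BFOP}.

There is a known obstruction. The proofs in \cite{MS,IMT} show that the distance measure has a continuous density. Below $\frac{d+1}2$ this density can be unbounded for the Euclidean norm when $d=2,3$, and for a norm built from paraboloids in every dimension \cite{IS}. To lower the exponent for continuity, one must therefore use more than the curvature of the sphere.

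We use the fact that $|x-y|^2$ is a positive definite quadratic form. The part of the spherical average at frequency $R$ is a superposition of about $R$ unitary Schr\"odinger propagators $U_\tau$, with $R\le\tau\le2R$. The Mattila--Sj\"olin exponent corresponds to the bound $R^{1/2}$ for this superposition. We show that between two fractal sets of dimension near $\frac d2$ the propagators are almost orthogonal, so that $R^{1/2}$ can be replaced by a small power of $R$.

The following notation is used throughout.

\begin{definition}
\begin{enumerate}
\item $|X|$ is Lebesgue measure, $\#X$ is cardinality, $\B(x,r)$ is an open ball, and $\lambda X=\{\lambda x:x\in X\}$.
\item $e(t)=e^{2\pi it}$, $\widehat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$, and $q_\tau(x)=e(\tau|x|^2/2)$.
\item A non-zero compactly supported measure $\mu$ is \emph{$s$-Frostman} if $\mu(\B(x,r))/r^s$ is bounded.
\item The letters $C,c$ denote positive \emph{absolute} constants, which may change from line to line. The constant implied by $\lesssim$ may depend on $d$.
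\item We put
\[
\gamma_d=\frac{(\log d)^3}{\sqrt d},\qquad s_d=\frac d2+\gamma_d .
\]
\end{enumerate}
\end{definition}

\subsection{Summary of main results}
Let $d$ be large, and let $A,B\subset\R^d$ be compact sets of dimension greater than $s_d$.
\begin{enumerate}
\item The set $\Delta(A,B)$ contains an interval (Theorem \ref{dist}). The analogous statement holds for chains (Corollary \ref{chains}).
\item The set $A+B+S^{d-1}$ has non-empty interior, and this can fail in any dimension below $\frac d2$ (Theorem \ref{sum}).
\item Both conclusions come from an $L^2$ bound for spherical averages between Frostman measures (Theorem \ref{operator}).
\end{enumerate}

\section{The statements of our results}

From now on $d\ge d_0$, where $d_0$ is a sufficiently large absolute constant.

\subsection{Distance sets}

\begin{theorem}\label{dist}
If $A,B\subset\R^d$ are compact and $\dH A,\dH B>s_d$, then
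\[
\Delta(A,B)^\circ\neq\emptyset .
\]
More precisely, if $\mu$ and $\nu$ are $s$-Frostman with $s>s_d$, then the image of $\mu\times\nu$ under $(x,y)\mapsto|x-y|^2/2$ has a H\"older continuous density.
\end{theorem}

\begin{corollary}\label{chains}
If $A\subset\R^d$ is compact and $\dH A>s_d$, then for every $k\ge1$ the set
\[
\{(|x_0-x_1|,\dots,|x_{k-1}-x_k|):x_0,\dots,x_k\in A\text{ distinct}\}
\]
has non-empty interior in $\R^k$.
\end{corollary}

\subsection{Sums of two sets and a sphere}

\begin{theorem}\label{sum}
If $A,B\subset\R^d$ are compact and $\dH A,\dH B>s_d$, then
\[
(A+B+S^{d-1})^\circ\ne\emptyset .
\]
For every $0<s<\frac d2$ there is a compact set $A$ with $\dH A=s$ and $(A+A+S^{d-1})^\circ=\emptyset$.
\end{theorem}

These three results are proved in Section \ref{sec:final}.

\begin{remark}
Thus the critical dimension for each of the two problems lies between $\frac d2$ and $\frac d2+d^{-1/2+o(1)}$. We do not prove that it equals $\frac d2$. The constant $d_0$ is large, and our method says nothing new about the plane.
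\end{remark}

\subsection{The underlying estimates}

In the rest of the paper $R$ is a power of $2$.

\begin{theorem}\label{operator}
Let $s_d<s\le\frac d2+1$. Let $\mu,\nu$ be measures on $\B(0,1)$ which give mass at most $r^s$ to every ball of radius $r$. Let $R\ge1$, and let $a$ be measurable with $|a|\le1$. Then the integral operator with kernel
\[
\int_R^{2R}a(\tau)\,q_\tau(x-y)\,d\tau
\]
has norm $\lesssim R^{s_d-s}$ from $L^2(\mu)$ to $L^2(\nu)$.
\end{theorem}

The proof, in Section \ref{sec:operator}, reduces this to a statement about the unitary operators
\[
U_\tau f(y)=\tau^{d/2}\int q_\tau(x-y)f(x)\,dx=\tau^{d/2}q_\tau(y)\,\widehat{q_\tau f}(\tau y)
\]
on $L^2(\R^d)$. An \emph{$R$-set} is a union of open cubes of the grid of side $1/R$, contained in $[-2,2]^d$. We write
\[
V=R^{-d/2}
\]
for the volume of an $R$-set with $R^{d/2}$ cubes.

\begin{proposition}\label{ortho}
Let $R\ge R_0(d)$, and let $A,B$ be $R$-sets such that
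\begin{equation}\label{KT}
|A\cap\B(x,r)|,\ |B\cap\B(x,r)|\le R^5Vr^{d/2}\qquad\text{for all }x\in\R^d,\ r\ge\tfrac1{2R}.
\end{equation}
Then, for every measurable $a$ with $|a|\le1$,
\[
\Big\|\int_R^{2R}a(\tau)\,1_BU_\tau1_A\,d\tau\Big\|\le R^{\gamma_d}.
\]
\end{proposition}

This is proved in Section \ref{sec:ortho}. Orthogonality between $U_\tau$ and $U_{\tau'}$ can fail when $\tau-\tau'$ resonates with an additively structured part of $A$ or $B$, as happens for lattices. We show that there are few such resonances.

\begin{definition}
Let $K\ge R$. A \emph{$K$-piece} is an $R$-set $X$ such that
\[
|X|\ge V/K,\qquad |X-X|\le KV,\qquad |X\cap\B(x,r)|\le KVr^{d/2}\quad\big(r\ge\tfrac1{2R}\big).
\]
For non-empty $R$-sets $X,Y$ and $\sigma\in\R$ we put $\rho_X=1_X/|X|$ and
\[
\beta_\sigma(X,Y)=\E\,e\big(\sigma(x-x')\cdot(y-y')\big)=\E\,\big|\widehat{\rho_X}(\sigma(y-y'))\big|^2 ,
\]
where $x,x'\in X$ and $y,y'\in Y$ are independent and uniformly distributed.
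\end{definition}

\begin{proposition}\label{few}
Let $R\ge R_0(d)$ and let $X$ be a $K$-piece. Let $S\subset\R$ be a $1$-separated set of diameter at most $R$ such that $\beta_\sigma(X,X)\ge1/K$ for all $\sigma\in S$. Then
\[
\#S\le K^{C(\log d)^5/d}.
\]
\end{proposition}

\section{History and proof for Proposition \ref{few}}

\subsection{History}

Katz and Tao \cite{KT} related the distance problem to the non-existence of approximate subrings of $\R$ of intermediate dimension, which Bourgain \cite{Bo} then established. Our proof follows this philosophy. Ratios of resonances almost preserve $X-X$, so their sums and products give further, weaker resonances. Decoupling shows that the resonances in $[0,M]$ have measure not much larger than $M^{1/2}$. If $S$ were large, few ring operations would produce $M^{0.7}$ separated resonances.

We need a nearly optimal bound on the number of operations, so we prove the expansion directly. The idea of adding many sets which branch at the same scale comes from the work of Hochman \cite{H} and Varj\'u \cite{V}. The counting in Lemma \ref{cantor} is a version of the order-shattering form of the Sauer--Shelah lemma \cite{ARS}.

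\subsection{Preliminaries}

In Sections 3 and 4 we assume that $R\ge R_0(d)$. Hence any constant depending only on $d$ is at most $R$, and can be absorbed into $R^C$ or $K^C$. It is important that these exponents $C$ do not depend on $d$.

We write $P\prec_NQ$ if $P$ is covered by at most $N$ translates of $Q$. We use the following results; for the first three see \cite{TV}.

\begin{itemize}
\item[(T1)] \emph{Ruzsa's covering lemma.} If $P,Q\subset\R^d$ are non-empty, bounded and open, then $P\prec_NQ-Q$ with $N=|P-Q|/|Q|$.
\item[(T2)] \emph{Pl\"unnecke--Ruzsa.} If $P$ is bounded and open and $|P-P|\le N|P|$, then a sum of $k$ sets, each equal to $P$ or $-P$, has measure at most $N^k|P|$.
\item[(T3)] \emph{Balog--Szemer\'edi--Gowers.} Let $N\ge2$. If a finite set $P\subset\Z^d$ has at least $(\#P)^3/N$ solutions of $p_1-p_2=p_3-p_4$, then some $P'\subset P$ satisfies $\#P'\ge N^{-C}\#P$ and $\#(P'-P')\le N^C\#P$.
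\item[(T4)] \emph{Bourgain--Demeter} \cite{BD}. Let $p=2+\frac4d$. Suppose that the Fourier transform of $u:\R^{d+1}\to\mathbb C$ is supported in the $1/M$-neighbourhood of $\{(z,|z|^2/2):z\in[-4,4]^d\}$. Then
\[
\|u\|_p\le C_{d,\varepsilon}M^\varepsilon\Big(\sum_Q\|u_Q\|_p^2\Big)^{1/2},
\]
where $Q$ runs over a grid of cubes of side $M^{-1/2}$, and $u_Q$ is the Fourier restriction of $u$ to $Q\times\R$.
\item[(T5)] \emph{Mendel--Naor} \cite{MN}. Every metric space with $N$ points has a subset of at least $N^{1/2}$ points on which the metric is within an absolute constant factor of an ultrametric.
\item[(T6)] \emph{Mann} \cite{Ma}. Let $P$ be a set of non-negative integers with $0\in P$ and $\#(P\cap[1,x])\ge\eta x$ for all integers $x\ge1$. Then its $k$-fold sumset has at least $\min(1,k\eta)x$ elements in $[1,x]$, for all such $x$.
\end{itemize}

The next fact follows from the definition of a piece, (T1) and (T2).

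\begin{fact}\label{basic}
Let $X$ be a $K$-piece, and let $\Sigma$ be a sum of at most six sets $\pm X$. Then $|\Sigma|\le K^CV$, and
\begin{equation}\label{frost}
\rho_X(\B(x,r))\le K^2r^{d/2}\qquad\big(r\ge\tfrac1{2R}\big).
\end{equation}
If $Y\subset X$ is open and $|Y|\ge|X|/N$, then $\Sigma\prec_{K^CN}Y-Y$.
\end{fact}

We also note that $\beta_\sigma(X,Y)$ is even in $\sigma$ and symmetric in $X,Y$. Moreover,
\begin{equation}\label{schatten}
\beta_\sigma(X,Y)=\sum_n\varsigma_n^4,
\end{equation}
where the $\varsigma_n$ are the singular values of the operator $L^2(\rho_X)\to L^2(\rho_Y)$ with kernel $e(\sigma x\cdot y)$.

\subsection{Two resonances give a dilation}

\begin{lemma}\label{dual}
Let $X,X',Y$ be $K$-pieces, $1\le M\le2R$ and $|\sigma|\le2M$. If $\beta_\sigma(X,Y)\ge1/K$ and $\beta_M(X',Y)\ge1/K$, then
\[
\sigma(X-X)\prec_{K^C}M(X'-X')+\B(0,2).
\]
If $M\ge R$, the ball can be omitted.
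\end{lemma}

\begin{proof}
By averaging, there are $y_1,y_2$ such that the open sets
\begin{equation}\label{Y1}
\begin{aligned}
Y_1&=\big\{y\in Y:|\widehat{\rho_X}(\sigma(y-y_1))|^2>\tfrac1{2K}\big\},\\
Y_2&=\big\{y\in Y:|\widehat{\rho_{X'}}(M(y-y_2))|^2>\tfrac1{2K}\big\}
\end{aligned}
\end{equation}
have measure at least $|Y|/(2K)$. The integral of $|Y_1\cap(Y_2+z)|$ over $z\in Y-Y$ equals $|Y_1||Y_2|$. So this intersection has measure at least $K^{-C}|Y|$ for some $z$. Consequently
\[
F(y)=\widehat{\rho_X}(\sigma(y-y_1))\,\widehat{\rho_{X'}}(M(y-z-y_2))
\quad\text{satisfies}\quad\int|F|^2\rho_Y\ge K^{-C}.
\]

Let $P$ be the law of $\sigma x+Mx'$, where $x\in X$ and $x'\in X'$ are independent and uniform. Then $F=\widehat m$ for a complex measure $m$ with $|m|\le P$. Fix a smooth $\phi$ supported in $\B(0,1)$ with $|\widehat\phi|\ge1$ on $[-2,2]^d$. The function $G=F\widehat\phi$ has spectrum in a ball of radius $\lesssim M$. Hence $|G|^2\lesssim|G|^2*M^d|\psi(M\cdot)|$ for a fixed Schwartz function $\psi$. By \eqref{frost} for $Y$ and Plancherel's theorem,
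\[
K^{-C}\le\int|G|^2\rho_Y\lesssim K^2M^{d/2}\|m*\phi\|_2^2\lesssim K^2M^{d/2}\sup_tP(\B(t,1)).
\]

Choose $t$ with $P(\B(t,1))\ge K^{-C}M^{-d/2}$, and put
\[
X''=\{x\in X:\sigma x\in t-MX'+\B(0,1)\}.
\]
By \eqref{frost} for $X'$ we have $P(\B(t,1))\le\rho_X(X'')K^2M^{-d/2}$. So $|X''|\ge K^{-C}|X|$, and Fact \ref{basic} gives $X-X\prec_{K^C}X''-X''$. Since $\sigma(X''-X'')\subset M(X'-X')+\B(0,2)$, the first claim follows.

If $M\ge R$, then $\B(0,1)\subset MD'$, where $D'=X'-X'$. The second claim follows because $D'+D'+D'\prec_{K^C}D'$.
\end{proof}

\subsection{A factorization norm}

To add resonances we use Grothendieck's factorization norm. For bounded open sets $P,Q\subset\R^d$, let $\cN(P,Q)$ be the infimum of $\sup_\xi\|u_\xi\|\cdot\sup_y\|v_y\|$ over all representations
\[
e(\xi\cdot y)=\langle u_\xi,v_y\rangle\qquad(\xi\in P,\ y\in Q)
\]
by Borel maps into a separable Hilbert space. We also allow $P=\{0\}$, for which $\cN=1$.

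This quantity is symmetric and monotone in $P,Q$. It does not change when either set is translated or reflected, and $\cN(\lambda P,Q)=\cN(P,\lambda Q)$. Taking direct sums and tensor products gives, respectively,
\begin{equation}\label{rules}
P\prec_NP'\ \Longrightarrow\ \cN(P,Q)\le N\cN(P',Q),\qquad
\cN(P+P',Q)\le\cN(P,Q)\,\cN(P',Q).
\end{equation}
In the second rule, a Borel decomposition of the points of $P+P'$ is obtained by taking the second summand from a countable dense set. Finally, the Taylor series of the exponential shows that $\cN(P,Q)\le\exp(2\pi\sup_P|\xi|\sup_Q|y|)$.

\begin{lemma}\label{equiv}
Let $X$ be a $K$-piece and $D=X-X$.
\begin{itemize}
\item[(i)] If $\beta_\sigma(X,X)\ge1/K$, then $\cN(\sigma D,X)\le K^C$.
\item[(ii)] If $\beta_\sigma(X,X)\ge1/K$ and $\beta_{\sigma'}(X,X)\ge1/K$, then $\beta_{\sigma-\sigma'}(X,X)\ge K^{-C}$.
\end{itemize}
\end{lemma}

\begin{proof}
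(i) Define $Y_1$ as in \eqref{Y1}, with $Y=X$. For $x\in X$ and $\eta\in\sigma(Y_1-y_1)$,
\[
e(x\cdot\eta)=\int1_X(z+x)\cdot\frac{1_D(z)\,e(-z\cdot\eta)}{\widehat{1_X}(\eta)}\,dz .
\]
This is a representation in $L^2(\R^d)$, and it gives
\[
\cN(X,\sigma Y_1)\le(2K|D|/|X|)^{1/2}\le K^C .
\]
Applying the second rule in \eqref{rules} in each variable, we get $\cN(\sigma D,Y_1-Y_1)\le K^C$. By Fact \ref{basic}, $X\prec_{K^C}Y_1-Y_1$, and (i) follows.

(ii) The set $(\sigma-\sigma')X$ lies in a translate of $\sigma D-\sigma'D$. So $\cN((\sigma-\sigma')X,X)\le K^C$, by (i) and \eqref{rules}. A representation writes the operator on $L^2(\rho_X)$ with kernel $e((\sigma-\sigma')x\cdot y)$ as a product of two Hilbert--Schmidt operators. Hence its singular values satisfy $\sum\varsigma_n\le K^C$. The kernel has modulus one, so
\[
1=\sum\varsigma_n^2\le\Big(\sum\varsigma_n\Big)^{2/3}\Big(\sum\varsigma_n^4\Big)^{1/3}.
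\]
Now use \eqref{schatten}.
\end{proof}

The next lemma is the source of the factor $1/d$ in Proposition \ref{few}. It is also where we use that $|x|^2$ is positive definite.

\begin{lemma}\label{half}
Let $X$ be a $K$-piece, $1\le M\le R^2$ and $Z\ge1$. Then
\[
\big|\{\sigma\in[-M,M]:\cN(\sigma X,X)\le Z\}\big|\lesssim M^{0.55}(ZK^3)^{4/d}.
\]
\end{lemma}

\begin{proof}
Let $f=\rho_X*\rho_{-X}$ and $p=2+\frac4d$. Since $f$ is a probability density on $X-X$, we have $\|f\|_2^2\ge K^{-2}|X|^{-1}$. Suppose that $\cN(\sigma X,X)\le Z$. In the identity
\[
(q_\sigma f)(z)=\int(q_\sigma\rho_X)(x)\,(q_\sigma\rho_X)(x-z)\,e(-\sigma x\cdot(x-z))\,dx,
\]
write the last factor as an inner product. This exhibits $q_\sigma f$ as a convolution of two Hilbert space valued functions. By Plancherel and Cauchy--Schwarz,
\[
\|\widehat{q_\sigma f}\|_1\le Z\|\rho_X\|_2^2\le ZK^2\|f\|_2^2 .
\]
As $\|\widehat{q_\sigma f}\|_2=\|f\|_2$, H\"older's inequality gives
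\begin{equation}\label{lower}
\|\widehat{q_\sigma f}\|_p^p\ge\|f\|_2^{2(p-1)}\,\|\widehat{q_\sigma f}\|_1^{-(p-2)}\ge(ZK^2)^{-4/d}\|f\|_2^2 .
\end{equation}

Fix a Schwartz function $\chi$ with $|\chi|\ge1$ on $[-1,1]$ and $\widehat\chi$ supported in $[-1,1]$. We apply (T4) to $u(\xi,\sigma)=\chi(\sigma/M)\,\widehat{q_\sigma f}(-\xi)$. Its parts satisfy $\|u_Q\|_\infty\lesssim\int_Qf$ and $\|u_Q\|_2^2\lesssim M\int_Qf^2$. By \eqref{frost},
\[
\sum_Q\Big(\int_Qf\Big)^2\le\max_Q\int_Qf\lesssim K^2M^{-d/4}.
\]
Therefore (T4) and H\"older's inequality give
\[
\|u\|_p^p\lesssim M^{0.05}\Big(\sum_Q\|u_Q\|_\infty^2\Big)^{2/d}\sum_Q\|u_Q\|_2^2\lesssim M^{0.55}K^{4/d}\|f\|_2^2 .
\]
This bounds the measure of the set of $\sigma\in[-M,M]$ which satisfy \eqref{lower}, as claimed.
\end{proof}

\subsection{Sums of dilated Cantor sets}

We first find a uniformly branching Cantor set inside any large set of reals.

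\begin{lemma}\label{cantor}
There is an absolute constant $C_0$ with the following property. Let $n\ge n_0(d)$ be an integer. Let $S\subset\R$ be $1$-separated, of diameter at most $2^n$, with $\#S=2^{\alpha n}$ and $\alpha\ge1/d$. Then there are an integer $v\ge n/d^3$, a number $\theta\in[d^{-4},\frac12]$, a set $I\subset\{0,\dots,v\}$ and a map $t:\{0,1\}^I\to S$ such that:
\begin{itemize}
\item[(i)] $\theta v\ge c\alpha n/(\log d)^2$;
\item[(ii)] $\#(I\cap[0,g))\ge\theta g$ for $g=1,\dots,v$;
\item[(iii)] if $i$ is the smallest index at which $\omega$ and $\omega'$ differ, then
\[
C_0^{-1}2^{v-i}\le|t(\omega)-t(\omega')|\le2^{v-i}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
By (T5), there are $S'\subset S$ with $\#S'\ge2^{\alpha n/2}$ and an ultrametric $\varrho$ on $S'$ with $|x-y|\le\varrho(x,y)\le C_0|x-y|$. After rounding up, we may assume that its non-zero values have the form $2^u$ with integers $0\le u<2n$.

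Say that a set $U$ of such integers is \emph{realized} in $S''\subset S'$ if there is a map $t:\{0,1\}^U\to S''$ such that $\varrho(t(\omega),t(\omega'))=2^u$ whenever $u$ is the largest index at which $\omega,\omega'$ differ. Put $b=C_0+1$. We claim that
\begin{equation}\label{shatter}
\sum_{U\text{ realized in }S''}b^{\#U}\ge\#S''.
\end{equation}
For a single point, take $U=\emptyset$. Otherwise let $2^u$ be the $\varrho$-diameter of $S''$. The relation $\varrho<2^u$ splits $S''$ into at least two classes. There are at most $b$ of them, since their representatives are $2^u/C_0$-separated in an interval of length $2^u$. A set $U$ realized in a class has all its elements below $u$, and it is realized in $S''$. If it is realized in at least two classes, then $U\cup\{u\}$ is also realized in $S''$. So \eqref{shatter} follows by induction.

Let $U$ be a largest set realized in $S'$, and $k=\#U$. By \eqref{shatter}, $2^{\alpha n/2}\le(Cn/k)^k$. Since $\alpha\ge1/d$ and $d$ is large, this gives first $k\ge n/d^2$ and then $k\ge c\alpha n/\log d$.

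Put $a=k/(8\log d)$ and $\Phi(x)=a\log(1+x/a)$. Then $2n/a\le d^3$, so $\Phi(2n)\le k/2$. Choose an integer $v\in[0,2n]$ which maximizes $\#(U\cap[0,v])-\Phi(v)$. The maximum is at least $k/2$, so $v\ge k/2-1\ge a$. By maximality and concavity,
\[
\#(U\cap(v-g,v])\ge g\,\Phi'(v)\ge\frac{ga}{2v}\qquad(g=1,\dots,v).
\]
Take $\theta=a/(2v)$ and $I=\{v-u:u\in U,\ u\le v\}$. To define $t$, set the coordinates with $u>v$ equal to $0$.
\end{proof}

In the next lemma, $\ell(\lambda)$ should be thought of as the cost of producing $\lambda$.

\begin{lemma}\label{expand}
Let $v\ge v_0(d)$ and $\theta\in[d^{-4},\frac12]$, and let $I\subset\{0,\dots,v\}$ satisfy Lemma \ref{cantor}(ii). Let $\cT\subset[0,1]$ be the image of a map $t$ on $\{0,1\}^I$, with $0\in\cT$. Suppose that changing the $i$-th coordinate of any $\omega$ changes $t(\omega)$ by an amount between $C_0^{-1}2^{-i}$ and $C_02^{-i}$ in absolute value. Let $\ell:\R\to[0,\infty)$ satisfy
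\begin{equation}\label{ring}
\begin{gathered}
\ell(\lambda\lambda')\le\ell(\lambda)+\ell(\lambda'),\qquad
\ell(\lambda+\lambda')\le\ell(\lambda)+\ell(\lambda')+C,\\
\ell\le C\ \text{ on }\ (\cT-\cT)\cup\{2,\tfrac12\}.
\end{gathered}
\end{equation}
Then there is a $c2^{-v}$-separated set of at least $2^{0.7v}$ numbers $\lambda$ with $|\lambda|\lesssim1$ and
\[
\ell(\lambda)\le C(\log d)^3/\theta .
\]
\end{lemma}

\begin{proof}
Put $L=\lceil\log_2(1/\theta)\rceil$, so that $L\le C\log d$.

\emph{Step 1: multipliers of every size.} For $g\in\{0,\dots,v\}$, let $k(g)\ge1$ be the least number of terms from $I\cup\{1\}$ with sum $g$. Note that $0\in I$. For integers $1\le x\le v$, the set $I\cup\{1\}$ has at least $\max(1,\theta x-1)\ge\theta x/2$ elements in $[1,x]$. Adjoin all integers above $v$ and apply (T6). This gives
\begin{equation}\label{mann}
\#\{1\le g\le x:k(g)\le k\}\ge\min(1,k\theta/2)\,x\qquad(x\le v).
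\end{equation}
In particular $k(g)\le C/\theta$ for every $g$. A suitable product of $k(g)$ positive numbers from $(\cT-\cT)\cup\{\frac12\}$ is within a factor $C_0^{k(g)}$ of $2^{-g}$. Correcting it by a power of $2$, we obtain
\[
\lambda_g=2^{-h_g},\qquad h_g\in[g,g+1),\qquad\ell(\lambda_g)\le Ck(g).
\]

\emph{Step 2: spreading the branching scales.} Fix $I_0\subset I\cap[0,v/50)$ with $\theta v/100\le\#I_0\le\theta v/2$. For a finite list $\mathbf a=(a_1,\dots,a_Q)$ of numbers in $(0,1]$, define
\[
\operatorname{cost}(\mathbf a)=\max_{t_1,\dots,t_Q\in\cT}\ell\Big(\sum_la_lt_l\Big),\qquad
\Omega(\mathbf a)=\bigcup_l\big(I_0+\log_2(1/a_l)+[0,2)\big).
\]
Start with $\mathbf a^0=(1)$. Write $\Omega_s=\Omega(\mathbf a^s)$, $k_s=400L^22^s$ and $x=\lfloor v/(50L)\rfloor$. As long as $k_s\theta\le2$, let $\mathbf a^{s+1}$ be the concatenation of $\mathbf a^s$ and $\lambda_g\mathbf a^s$, for a suitable
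\[
g\in G_s=\{1\le g\le x:k(g)\le k_s\}.
\]
Then $\Omega_{s+1}=\Omega_s\cup(\Omega_s+h_g)$. In particular $|\Omega_s|\le2^s\theta v$, and \eqref{mann} gives $\#G_s\ge2L|\Omega_s|$.

The components of $\Omega_s$ have length at least $2$. So each set $y-\Omega_s$ contains at most $2|\Omega_s|$ of the numbers $h_g$. Integrating over $y\in\Omega_s$, we get
\[
\sum_{g\in G_s}|\Omega_s\cap(\Omega_s+h_g)|\le2|\Omega_s|^2 .
\]
Thus $g$ can be chosen so that $|\Omega_{s+1}|\ge(2-1/L)|\Omega_s|$.

The construction stops at the first $s$ with $k_s\theta>2$, and this $s$ is at most $L$. At that point
\begin{equation}\label{spread}
\Omega_s\subset[0,v/20],\qquad|\Omega_s|\ge2^{s-1}|\Omega_0|\ge cv/L^2 .
\end{equation}
The costs satisfy $\operatorname{cost}(\mathbf a^{j+1})\le2\operatorname{cost}(\mathbf a^j)+Ck_j$. Either $s=0$ or $k_s\theta\le4$. In both cases
\[
\operatorname{cost}(\mathbf a^s)\le C2^s(1+sL^2)\le CL/\theta .
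\]

\emph{Step 3: covering most scales many times.} Choose an absolute integer $m$ so large that $N=\lfloor2^m/(32C_0^2)\rfloor\ge2^{0.9m}$. Let $j\in[v/10,v]$. By \eqref{spread}, the set $j-\Omega_s$ lies in $[0,v]$, and so it contains at least $|\Omega_s|/3$ of the numbers $h_g$. Hence a uniformly random $g\in\{0,\dots,v\}$ satisfies $j\in\Omega_s+h_g$ with probability at least $c/L^2$.

Take $CL^2$ independent values of $g$, with $C$ large. With probability at least $0.99$, at least $N$ of them satisfy $j\in\Omega_s+h_g$. So we can fix these values in such a way that this happens for all $j$ in a set
\[
J\subset m\Z\cap[0,v],\qquad\#J\ge0.8v/m .
\]
Let $\mathbf a$ be the concatenation of the corresponding lists $\lambda_g\mathbf a^s$. Its length is $\lesssim1$, and its cost is at most $CL^3/\theta$. For every $j\in J$ there are $N$ different indices $l$ such that
\begin{equation}\label{cover}
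2^{-j}\le a_l2^{-i}\le4\cdot2^{-j}\quad\text{for some }i\in I_0 .
\end{equation}

\emph{Step 4: counting sums.} Consider $\sum_la_lt(\omega^l)$, starting with $\omega^l=0$ for all $l$. Go through $j\in J$ in increasing order. At stage $j$, for each of the $N$ indices $l$ in \eqref{cover}, we may change the $i$-th coordinate of $\omega^l$.

These changes affect different summands. Each alters the sum by an amount between $2^{-j}/C_0$ and $4C_02^{-j}$ in absolute value. So there are $N+1$ choices whose results are $2^{-j}/C_0$-separated: begin with the choice that minimizes the sum, and reverse one decision at a time. All later stages together alter the sum by at most
\[
8C_0N2^{-j-m}\le2^{-j}/(4C_0).
\]
We obtain $(N+1)^{\#J}\ge2^{0.7v}$ sums, and they are $2^{-v}/(2C_0)$-separated.
\end{proof}

\subsection{Proof of Proposition \ref{few}}

Write $R=2^n$ and $\#S=2^{\alpha n}$. Since $K\ge R$, we may assume that $\alpha\ge1/d$. Apply Lemma \ref{cantor}, and let $M$ be the diameter of the image of $t$. As $0\in I$, we have $2^v/C_0\le M\le2^v$. Also $1\le M\le R$. Let $\cT\subset[0,1]$ be this image, translated to start at $0$ and divided by $M$. By Lemma \ref{equiv}(ii),
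\begin{equation}\label{diffs}
\beta_{\lambda M}(X,X)\ge K^{-C}\qquad\text{for all }\lambda\in\cT-\cT .
\end{equation}
This includes $\lambda=1$.

Put $D=X-X$ and $H=D+\B(0,2/M)$. The set $H$ is symmetric, and $H+H\prec_{K^C}H$ by Fact \ref{basic}. Define $\ell(\lambda)$ by letting $K^{\ell(\lambda)}$ be the least number of translates of $H$ which cover $\lambda H$. We check \eqref{ring}.

The two inequalities and the bound on $\ell(2)$ are immediate. By (T1) with $P=H$ and $Q=2H$, we have $H\prec_{K^C}2(H+H)$. Hence $\ell(\frac12)\le C$. For $\lambda\in\cT-\cT$, Lemma \ref{dual} and \eqref{diffs} give $\lambda D\prec_{K^C}H$. Since $\lambda H\subset\lambda D+H$, it follows that $\ell(\lambda)\le C$.

Next, $MH=MD+\B(0,2)$, so Lemma \ref{equiv}(i) and \eqref{rules} give $\cN(MH,X)\le K^C$. If $|\sigma-\lambda M|\le1$, then $\sigma X$ lies in a translate of $\lambda MH+\B(0,2\sqrt d)$. By \eqref{rules} again,
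\[
\cN(\sigma X,X)\le K^{\ell(\lambda)+C}.
\]

Apply this to the numbers $\lambda$ given by Lemma \ref{expand}. We find a set of $\sigma$ of measure at least $c2^{0.7v}$ on which $|\sigma|\lesssim M$ and $\cN(\sigma X,X)\le K^{C(\log d)^3/\theta}$. Lemma \ref{half} now yields
\[
2^{0.7v}\lesssim2^{0.55v}K^{C(\log d)^3/(\theta d)}.
\]
Since $v\ge n/d^3$ is large, it follows that $\theta v\le C(\log d)^3d^{-1}\log_2K$. By Lemma \ref{cantor}(i), $\alpha n\le C(\log d)^5d^{-1}\log_2K$, as required. \qed

\section{Proof of Proposition \ref{ortho}}\label{sec:ortho}

For $u\in[0,1)$, put $\tau_j=R\exp((j+u)/R)$ and $\mathcal I=\{j\ge0:\tau_j\le2R\}$. These frequencies are $1$-separated, and $\#\mathcal I\le R$. Moreover,
\[
\int_R^{2R}a(\tau)U_\tau\,d\tau=\int_0^1\sum_{j\in\mathcal I}a(\tau_j)\frac{\tau_j}R\,U_{\tau_j}\,du .
\]
So, for large $d$ and $R$, it is enough to fix $u$ and prove that
\begin{equation}\label{goal}
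\Big\|\sum_{j\in\mathcal I}c_j1_BU_{\tau_j}1_A\Big\|\lesssim R^{C(\log d)^{5/2}/\sqrt d}\qquad\text{whenever }|c_j|\le1 .
\end{equation}
We first prove an estimate for pieces, and then reduce \eqref{goal} to it.

\subsection{Almost orthogonality for pieces}

For a $K$-piece $X$ with $D=X-X$, define
\[
w_X=1_{X+D}*\rho_X*\rho_{-X}.
\]
By Fact \ref{basic}, Plancherel and Cauchy--Schwarz,
\begin{equation}\label{w}
1_X\le w_X\le1,\qquad|\{w_X\ne0\}|\le K^CV,\qquad\|\widehat{w_X}\|_1\le K^C .
\end{equation}
The first two inequalities lose no power of $K$, and this is essential below.

\begin{lemma}\label{bessel}
Let $X$ be a $K$-piece and $f\in L^2(X)$. If the sets $\Xi_j\subset\R^d$ have measure at most $K/V$, then
\[
\sum_{j\in\mathcal I}\int_{\Xi_j}|\widehat{q_{\tau_j}f}|^2\lesssim K^{C(\log d)^5/d}\|f\|_2^2 .
\]
\end{lemma}

\begin{proof}
By duality it is enough to bound $\|\sum_jq_{\tau_j}\widehat{h_j}\|_{L^2(X)}^2$ by the same factor times $\sum_j\|h_j\|_2^2$, for $h_j\in L^2(\Xi_j)$. As $1_X\le w_X$, this squared norm is at most $\sum_{j,k}|I_{jk}|$, where
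\[
I_{jk}=\int w_X\,q_\sigma\,\widehat{h_j}\,\overline{\widehat{h_k}},\qquad\sigma=\tau_j-\tau_k .
\]
As $w_X\le1$, we have $|I_{jk}|\le\|h_j\|_2\|h_k\|_2$. We also have
\[
|I_{jk}|\le\|\widehat{w_Xq_\sigma}\|_\infty\|h_j\|_1\|h_k\|_1\le\frac KV\|\widehat{w_Xq_\sigma}\|_\infty\|h_j\|_2\|h_k\|_2 .
\]
With $x,x'$ independent and uniform in $X$,
\[
\widehat{w_Xq_\sigma}(\xi)=\int_{X+D}\E\big[q_\sigma(z+x-x')\,e(-\xi\cdot(z+x-x'))\big]\,dz .
\]
For fixed $z$, the expression in brackets is $e(-\sigma x\cdot x')$ times a unimodular function of $x$ and a unimodular function of $x'$. By \eqref{schatten}, its expectation is at most $\beta_\sigma(X,X)^{1/4}$ in absolute value. Hence
\[
|I_{jk}|\le\min\big(1,K^C\beta_{\tau_j-\tau_k}(X,X)^{1/4}\big)\|h_j\|_2\|h_k\|_2 .
\]
Fix $j$. Proposition \ref{few}, with $K^C$ in place of $K$, shows that the minimum exceeds $1/R$ for at most $K^{C(\log d)^5/d}$ values of $k$. The other values of the minimum sum to at most $1$. Schur's test completes the proof.
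\end{proof}

The next lemma lets us apply this estimate to both arguments of the bilinear form at once.

\begin{lemma}\label{both}
Let $X,Y$ be $K$-pieces, $f\in L^2(X)$, $g\in L^2(Y)$ and $R\le\tau\le2R$. There are sets $\Xi,\Xi'$ of measure at most $K^C/V$ such that
\[
\Big|\int(U_\tau f)\,g\Big|\le\|\widehat{q_\tau f}\|_{L^2(\Xi)}\|\widehat{q_\tau g}\|_{L^2(\Xi')}+R^{-1}\|f\|_2\|g\|_2 .
\]
\end{lemma}

\begin{proof}
Assume that $\|f\|_2=\|g\|_2=1$. Define $h$ by
\[
\widehat h(y)=\tau^{d/2}\,\widehat{q_\tau f}(\tau y)\,w_Y(y).
\]
Since $w_Y=1$ on $Y$,
\[
\int(U_\tau f)\,g=\int\widehat h\,q_\tau g=\int h\,\widehat{q_\tau g}.
\]
Let $\Xi=\tau\{w_Y\ne0\}$. By \eqref{w} we have $|\Xi|\le K^C/V$, and
\[
\|h\|_2\le\|\widehat{q_\tau f}\|_{L^2(\Xi)},\qquad
\|h\|_1\le\tau^{d/2}\|f\|_1\|\widehat{w_Y}\|_1\le K^{C_1}V^{-1/2},
\]
with $C_1$ absolute. Let $\Xi'=\{|\widehat{q_\tau g}|>R^{-1}K^{-C_1}V^{1/2}\}$. By Chebyshev's inequality, $|\Xi'|\le K^C/V$. The integral of $|h\,\widehat{q_\tau g}|$ outside $\Xi'$ is at most $1/R$. On $\Xi'$ we use Cauchy--Schwarz.
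\end{proof}

\begin{lemma}\label{matrix}
Let $X^i$ and $Y^k$, for $i,k\in\Z$, be $K$-pieces or empty. If $f_i\in L^2(X^i)$ and $g_k\in L^2(Y^k)$, then
\[
\sum_{i+k\in\mathcal I}\Big|\int(U_{\tau_{i+k}}f_i)\,g_k\Big|\lesssim K^{C(\log d)^5/d}\Big(\sum_i\|f_i\|_2^2\Big)^{1/2}\Big(\sum_k\|g_k\|_2^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{both} to each term. The error terms are acceptable, because each index occurs in at most $R$ pairs. To the main terms apply Cauchy--Schwarz in $(i,k)$. Then use Lemma \ref{bessel}, with $K^C$ in place of $K$, for each fixed $f_i$ and each fixed $g_k$.
\end{proof}

\subsection{Decomposition into pieces}

Additive energy enters here as it does in the fractal uncertainty principle of Dyatlov and Zahl \cite{DZ}. By \eqref{KT}, $|A|,|B|\le R^6V$. Let $X\subset A$ and $Y\subset B$ be non-empty $R$-sets, and $R\le\tau\le2R$. By \eqref{schatten},
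\begin{equation}\label{normbeta}
\|1_YU_\tau1_X\|\le\tau^{d/2}(|X||Y|)^{1/2}\beta_\tau(X,Y)^{1/4}\le R^7\beta_\tau(X,Y)^{1/4}.
\end{equation}
Cauchy--Schwarz and Plancherel give $\beta_\tau(X,Y)\le\tau^{-d/2}\|\rho_X*\rho_{-X}\|_2|Y|^{-1/2}$. Together with the first inequality in \eqref{normbeta}, this shows that
\[
\|1_YU_\tau1_X\|^8\le\tau^{3d}|Y|^3\,\|1_X*1_{-X}\|_2^2 .
\]

Suppose that $\|1_BU_{\tau_j}1_X\|\ge1/R$ for some $j\in\mathcal I$. Then
\[
|X|^3\ge\|1_X*1_{-X}\|_2^2\ge R^{-C}V^3 .
\]
The middle term is $\lesssim R^{-3d}$ times the number of additive quadruples among the centres of the cubes of $X$. So (T3) and \eqref{KT} show that $X$ contains an $R^C$-piece.

Starting from $X=A$, we remove such pieces for as long as possible. We do the same for $B$. This gives partitions
\[
A=A_*\cup\bigcup_aA_a,\qquad B=B_*\cup\bigcup_bB_b,
\]
in which the $A_a$ and $B_b$ are $R^C$-pieces, and
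\[
\|1_BU_{\tau_j}1_{A_*}\|\le1/R,\qquad\|1_{B_*}U_{\tau_j}1_A\|\le1/R\qquad(j\in\mathcal I).
\]
Each partition has at most $R^{C_2}$ pieces, with $C_2$ absolute.

For $j\in\mathcal I$, call $(a,b,j)$ \emph{active} if $\|1_{B_b}U_{\tau_j}1_{A_a}\|\ge R^{-2C_2-1}$. Put
\[
W_j=c_j\sum_{(a,b):\,(a,b,j)\text{ active}}1_{B_b}U_{\tau_j}1_{A_a}\quad(j\in\mathcal I),\qquad W_j=0\quad(j\notin\mathcal I).
\]
Then
\begin{equation}\label{error}
\|c_j1_BU_{\tau_j}1_A-W_j\|\le3/R\qquad(j\in\mathcal I).
\end{equation}
It remains to bound the norm of $W=\sum_jW_j$.

\subsection{Localization in a covering graph}

We cannot afford to sum over the pieces. Instead we take a high power of $W$ and keep track of the frequencies used along the way.

Define a bipartite graph with vertices $(a,i)$ and $(b,k)$, where $i,k\in\Z$. Join $(a,i)$ to $(b,k)$ when $(a,b,i+k)$ is active. On sequences of functions, define
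\[
(\widetilde W\mathbf f)_k=\sum_iW_{i+k}f_i,\qquad\pi\mathbf f=\sum_if_i .
\]
On finitely supported sequences we have $\pi\widetilde W=W\pi$ and $\pi\widetilde W^*=W^*\pi$.

Let $m=\lceil\sqrt d/(\log d)^{5/2}\rceil$. Fix an index $a_0$, and consider the ball of radius $2m$ about $(a_0,0)$ in the graph. Let $X^i$ be the union of those $A_a$ for which $(a,i)$ is in this ball. Define $Y^k$ from the $B_b$ in the same way. Let $\widetilde W_{a_0}$ be the operator with entries $1_{Y^k}W_{i+k}1_{X^i}$.

\begin{lemma}\label{fibre}
Each non-empty $X^i$ and each non-empty $Y^k$ is an $R^{Cm}$-piece.
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $X^i$, and only the bound on $|X^i-X^i|$ needs proof. Write $D_a=A_a-A_a$. Suppose that $(a_1,i_1)$ and $(a_2,i_2)$ have a common neighbour $(b,k)$. By \eqref{normbeta} and Lemma \ref{dual},
\[
\tau_{i_1+k}D_{a_1}\prec_{R^C}\tau_{i_2+k}D_{a_2},\qquad\text{that is,}\qquad
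\exp(i_1/R)D_{a_1}\prec_{R^C}\exp(i_2/R)D_{a_2}.
\]
Any two vertices $(a,i)$ and $(a',i)$ of the ball are joined by a path of length at most $4m$. Following this path gives $D_a\prec_{R^{Cm}}D_{a'}$. Therefore
\[
|A_a-A_{a'}|\le|D_a+D_{a'}|\le R^{Cm}V .
\]
Now sum over the at most $R^{2C_2}$ pairs $(a,a')$.
\end{proof}

Lemmas \ref{matrix} and \ref{fibre}, together with \eqref{error}, give
\begin{equation}\label{local}
\|\widetilde W_{a_0}\|\lesssim R^{Cm(\log d)^5/d}.
\end{equation}

Let $f\in L^2(A_{a_0})$, and let $\mathbf f$ be the sequence with $f_0=f$ and all other entries zero. Each application of $\widetilde W$ or $\widetilde W^*$ moves one step in the graph. Hence
\[
(W^*W)^mf=\pi(\widetilde W^*\widetilde W)^m\mathbf f=\pi(\widetilde W_{a_0}^*\widetilde W_{a_0})^m\mathbf f .
\]
The sequence on the right is supported in $|i|\le mR$, so
\[
\|(W^*W)^mf\|_2\le(2mR+1)^{1/2}\|\widetilde W_{a_0}\|^{2m}\|f\|_2 .
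\]
The operator $W$ annihilates functions which vanish on all the $A_a$. Summing over $a_0$, we get
\[
\|W\|^{2m}=\|(W^*W)^m\|\le R^C\max_{a_0}\|\widetilde W_{a_0}\|^{2m}.
\]
By \eqref{local} and the choice of $m$,
\[
\|W\|\lesssim R^{C/m+Cm(\log d)^5/d}\le R^{C(\log d)^{5/2}/\sqrt d}.
\]
This proves \eqref{goal}, and with it Proposition \ref{ortho}. \qed

\section{Proof of Theorem \ref{operator}}\label{sec:operator}

We may assume that $R\ge R_0(d)$. Fix a smooth probability density $\varphi$ supported in $\B(0,10^{-3})$, and let $\varphi_R=R^d\varphi(R\,\cdot)$. Define $J_\mu:L^2(\mu)\to L^2(\R^d)$ by $J_\mu f=(f\mu)*\varphi_R$. By Cauchy--Schwarz,
\begin{equation}\label{J}
\|J_\mu\|^2\le\|\mu*\varphi_R\|_\infty\lesssim R^d\max_Q\mu(Q)\lesssim R^{d-s},
\end{equation}
where $Q$ runs over the half-open grid cubes of side $1/R$. We first show that, for $|a|\le1$,
\begin{equation}\label{smooth}
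\Big\|\int_R^{2R}a(\tau)\,\tau^{-d/2}J_\nu^*U_\tau J_\mu\,d\tau\Big\|\lesssim R^{s_d-s}.
\end{equation}

Split each of the two measures into its restriction to the \emph{heavy} cubes, those of mass at least $R^{-4}V$, and the remaining \emph{light} part. If either measure is replaced by its light part, then \eqref{J} and the unitarity of $U_\tau$ bound the norm in \eqref{smooth} by a constant times
\[
R\cdot R^{-d/2}\cdot R^{d/4-2}\cdot R^{d/4}=R^{-1}\le R^{s_d-s}.
\]

For the heavy parts, let $A$ be the union of the open grid cubes whose closures meet the closure of a heavy cube of $\mu$. Define $B$ from $\nu$ in the same way. For $r\ge1/(2R)$,
\[
|A\cap\B(x,r)|\lesssim R^{-d}\,\frac{r^{d/2}}{R^{-4}V}=R^4Vr^{d/2},
\]
and likewise for $B$. So \eqref{KT} holds. Proposition \ref{ortho} and \eqref{J} give the bound $R^{-d/2}R^{\gamma_d}R^{d-s}=R^{s_d-s}$. This proves \eqref{smooth}.

It remains to remove the smoothing. The kernel of $\tau^{-d/2}J_\nu^*U_\tau J_\mu$ is $q_\tau(x-y)m_\tau(x-y)$, where
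\[
m_\tau(z)=\iint e\Big(\frac\tau R\,z\cdot(h-h')+\frac{\tau}{2R^2}|h-h'|^2\Big)\varphi(h)\varphi(h')\,dh\,dh' .
\]
On $\B(0,3)$ we have $|m_\tau-1|\le\frac12$, and each derivative of $m_\tau$ is bounded uniformly in $R$ and in $\tau\in[R,2R]$. Multiplying $1/m_\tau$ by a smooth cutoff and using Fourier inversion, we get
\[
\frac1{m_\tau(z)}=\int b_\tau(\zeta)e(\zeta\cdot z)\,d\zeta\quad(|z|\le2),\qquad|b_\tau(\zeta)|\lesssim(1+|\zeta|)^{-d-1}.
\]
Multiplying a kernel by $e(\zeta\cdot(x-y))$ does not change the operator norm. So the theorem follows by applying \eqref{smooth} to $a(\tau)b_\tau(\zeta)$ and integrating in $\zeta$. \qed

\section{Proofs of Theorems \ref{dist} and \ref{sum} and Corollary \ref{chains}}\label{sec:final}

By Frostman's lemma, a compact set of dimension greater than $s_d$ carries an $s$-Frostman measure for some $s>s_d$. Let $\mu,\nu$ be $s$-Frostman. After decreasing $s$ we may assume that $s\le\frac d2+1$, so that $\varepsilon=s-s_d$ lies in $(0,1)$.

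Fix an even $\Psi\in C_c^\infty(\R)$ which equals $1$ near $0$. For $t\in\R$, put
\[
k_n^t(z)=\int\Psi(2^{-n}\tau)\,e(-\tau t)\,q_\tau(z)\,d\tau=2^n\widehat\Psi\big(2^n(t-|z|^2/2)\big).
\]
Let $\mathcal A_n^t:L^2(\mu)\to L^2(\nu)$ be the operator with kernel $k_n^t(x-y)$. The difference $k_{n+1}^t-k_n^t$ involves boundedly many dyadic ranges of $|\tau|$, each comparable to $2^n$. We rescale the measures and apply Theorem \ref{operator}, taking complex conjugates for negative $\tau$. This gives
\begin{equation}\label{cauchy}
\|\mathcal A_{n+1}^t-\mathcal A_n^t\|\le C'2^{-\varepsilon n},\qquad
\|\partial_t(\mathcal A_{n+1}^t-\mathcal A_n^t)\|\le C'2^{(1-\varepsilon)n}.
\end{equation}
Here $C'$ depends only on $d$, the Frostman constants, and the radius of a ball containing both supports. Hence $\mathcal A_n^t$ converges in norm, uniformly in $t$, to a bounded operator $\mathcal A^t$ which is $\varepsilon$-H\"older in $t$.

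\begin{proof}[Proof of Theorem \ref{dist}]
The function $t\mapsto\langle\mathcal A_n^t1,1\rangle$ is the convolution of the image measure with an approximate identity. So its uniform limit $\langle\mathcal A^t1,1\rangle$ is a H\"older continuous density for the image measure. This density is positive on some interval. If $\mu$ and $\nu$ are carried by $A$ and $B$, that interval lies in the compact set $\{r^2/2:r\in\Delta(A,B)\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chains}]
Restrict an $s$-Frostman measure on $A$ to $k+1$ disjoint closed balls of positive mass, obtaining $\mu_0,\dots,\mu_k$. Consider the image of $\mu_0\times\dots\times\mu_k$ under the map with coordinates $|x_{i-1}-x_i|^2/2$. Its convolution with the product approximate identity is
\[
\langle\mathcal A_n^{t_k}\cdots\mathcal A_n^{t_1}1,1\rangle,
\]
where the operator with parameter $t_i$ maps $L^2(\mu_{i-1})$ to $L^2(\mu_i)$. By \eqref{cauchy}, this converges uniformly. So the image measure has a continuous density, and its support has non-empty interior.
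\end{proof}

\begin{proof}[Proof of Theorem \ref{sum}]
Let $\mu$ and $\nu$ be carried by $A$ and $B$. Apply \eqref{cauchy} to $\mu$ and the image of $\nu$ under $y\mapsto z-y$. It shows that $\mu*\nu*k_n^{1/2}(z)$ converges locally uniformly in $z$. The functions $k_n^{1/2}$ converge weakly to surface measure on $S^{d-1}$. So the convolution of $\mu*\nu$ with surface measure has a continuous density. It is non-zero and supported in $A+B+S^{d-1}$, which proves the first statement.

For the second, choose a rapidly increasing sequence of integers $N_i$ with $i!$ dividing $N_i$. Falconer's set
\[
E=\bigcap_i\big\{x\in[0,1]^d:\operatorname{dist}(x,N_i^{-1}\Z^d)\le N_i^{-d/s}\big\}
\]
has dimension $s$ \cite{F}. Fix $z\in\mathbb Q^d$. For large $i$, the numbers $|x+y-z|^2$ with $x,y\in E$ lie within $O(N_i^{-d/s})$ of a bounded part of $N_i^{-2}\Z$. Since $d/s>2$, they form a null set. Hence some $t>0$ differs from $|x+y-z|$ for all $x,y\in E$ and all $z\in\mathbb Q^d$. Then $E+E+tS^{d-1}$ misses $\mathbb Q^d$, and we take $A=t^{-1}E$.
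\end{proof}

\end{document}
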